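# The étale homotopy type of punctured Banach–Colmez spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fargues proved that the fibre $\mathbf B^{\varphi=\pi^d}\setminus\{0\}$ of the Abel–Jacobi map of the Fargues–Fontaine curve is simply connected for $d\ge3$, and for $d\ge 2$ in equal characteristic. We determine its entire profinite étale homotopy type for every $d\ge2$. More generally, we do so for every punctured absolute Banach–Colmez space of dimension at least two whose slopes are all positive or all negative. We also prove a purity theorem for rigid spaces, valid from dimension two on and in every characteristic.

## 1. Introduction

Let $E$ be a nonarchimedean local field with uniformizer $\pi$ and residue characteristic $p$. Let $k$ be an algebraic closure of its residue field. Put $n=[E:\mathbb Q_p]$ if $E$ is $p$-adic, and $n=\infty$ otherwise. We work with v-sheaves on perfectoid spaces over $k$.

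Consider a vector bundle on the Fargues–Fontaine curve
$$\mathcal E=\bigoplus_i\mathcal O(\lambda_i),\qquad \lambda_i=\pm d_i/h_i\ \text{ in lowest terms},\qquad d=\sum d_i,\quad h=\sum h_i,$$
whose slopes are all positive or all negative. Let $B$ be its absolute Banach–Colmez space: the sheaf $H^0(\mathcal E)$ in the positive case, and $H^1(\mathcal E)$ in the negative case. Put $U=B\setminus\{0\}$.

Let $\Pi(U)$ be the profinite étale homotopy type of $U$, that is, the profinite shape of its étale topos. Its fundamental group classifies finite étale covers, and its cohomology with finite coefficients is étale cohomology.

For $\mathcal E=\mathcal O(d)$ we get $U_d=\mathbf B_k^{\varphi=\pi^d}\setminus\{0\}$, the fibre of the Abel–Jacobi map $\mathrm{Div}^d\to\mathscr Pic^d$.

### Previously known results

* Fargues [F, Th. 5.4] proved that $\pi_1(U_d)=1$ for $d\ge3$, and for $d\geq 2$ if $n=\infty$. His equal characteristic argument applies whenever $d\ge 2$ and all slopes lie in $(0,n]$.
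* His $p$-adic proof uses purity for profinite subsets of smooth rigid spaces of dimension at least 3 [F, Th. 7.12]. He reports an unpublished argument of Gabber in dimension 2 and characteristic 0, which would give $\pi_1(U_2)=1$ [F, Rem. 7.21]. Hansen [H] proved purity in characteristic 0 for closed analytic subsets of codimension at least 2.
* Fargues and Scholze [FS, §§II.3, IV.5] proved that $U$ is a spatial diamond, cohomologically smooth for $\ell\ne p$. It follows from their results that $U$ has the $\mathbb F_\ell$-cohomology of $S^{2d-1}$.

For coefficients at $p$, Anschütz, Le Bras and Mann [ALM] proved that $\mathrm{Div}^1$ is cohomologically smooth. The recent preprint [B+] studies the $\mathcal O^\flat$-cohomology of characteristic $p$ period domains. I have not been able to compare it with this paper in detail. It may overlap with Proposition 5.2 below, in particular for one-dimensional spaces of negative slope.

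### Results

Write $S^m_\ell$ for the pro-$\ell$ completion of the $m$-sphere. Put $W^m_p=\varprojlim_N(\bigvee_{1}^N S^m)^\wedge_p$, where the transition maps collapse the last sphere.

**Theorem A.** *Let $d\ge2$. Then $U$ is simply connected, and*
$$\Pi(U)\simeq \Pi_p\times\prod_{\ell\ne p}S^{2d-1}_\ell,$$
*where $\Pi_p$ is given by the following table.*

| Case | Slopes | $\Pi_p$ | $m$ |
|---|---|---|---|
| (a) | all $\lambda_i>n$ | $S^m_p$ | $2d-nh-1$ |
| (b) | all $\lambda_i>0$, some $\lambda_i\le n$ | $W^m_p$ | $\sum_i\max(d_i,\,2d_i-nh_i)$ |
| (c) | all $\lambda_i<0$, $n<\infty$ | $S^m_p$ | $2d+nh-1$ |
| (d) | all $\lambda_i<0$, $n=\infty$ | a point | |

Taking $\mathcal E=\mathcal O(d)$ gives the sharp form of Fargues's theorem.

**Corollary B.** *Let $d\ge2$ and $m=\max(d,\,2d-n-1)$. Then $\pi_i(U_d)=0$ for all $i<m$, and*
$$\pi_m(U_d)\cong\begin{cases}\mathbb Z_p& \text{if } d>n,\\ \mathbb Z_p^{\mathbb N}&\text{if } d\le n.\end{cases}$$
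*If $d>n$, then $\pi_i(U_d)\cong\big(\pi_i(S^{2d-n-1})\otimes\mathbb Z_p\big)\times\prod_{\ell\ne p}\pi_i(S^{2d-1})\otimes\mathbb Z_\ell$ for every $i\geq 2$.*

The hypothesis $d\ge2$ is needed, since $U_1=\operatorname{Spa}k((t^{1/p^\infty}))$. For $d>n$ the answer resembles Riemann–Roch. At each prime the sphere has dimension $2d-1+\chi$, where $\chi$ is the Euler characteristic of the Galois cohomology of $E$ at that prime.

**Theorem C.** *Let $C$ be a complete algebraically closed nonarchimedean field of any characteristic. Let $X$ be a smooth rigid space over $C$ of pure dimension $d\ge2$. Let $Z\subset X(C)$ meet every affinoid open in a compact set. Then restriction is an equivalence between finite étale covers of $X$ and of $X\setminus Z$.*

The main new result is the determination of $\Pi(U)$, and hence of the exact connectivity of $U$. To my knowledge, simple connectivity in the generality of Theorem A is also new, as is Theorem C for surfaces in characteristic $p$. The prime-to-$p$ cohomology is reproved only for convenience.

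**Sources of the ideas.** Presenting $B$ as a quotient of a polydisc and applying purity is Fargues's strategy. Lemma 2.2 is a form of Dwork's transfer principle. Proposition 4.1(i) is a mod $p$ counterpart of the results on partially compact supports in [FS, §IV.5]. Lemma 5.1 is a version of the Amice–Colmez dictionary between functions on $\mathbb Z_p$ and principal parts of Laurent series. An $\ell$-adic Fourier transform for Banach–Colmez spaces is constructed in [AL].

## 2. Purity

In this section $C$ is as in Theorem C. Rigid spaces are adic spaces, all radii lie in $|C^\times|$, and "cover" means finite étale cover. Write $\mathbb B(\rho)$ for the closed disc of radius $\rho$, and $\mathbb B=\mathbb B(1)$.

A compact set $Z\subset\mathbb B^N(C)$ is closed in $\mathbb B^N$. Indeed, it is the intersection over $\epsilon$ of finite unions of closed sets $\{|t_i-z_i|<\epsilon\ \forall i\}$ with $z\in Z$. So $X\setminus Z$ is open in Theorem C.

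**Lemma 2.1.** *If $P$ is a closed polydisc of positive dimension and $Z\subset P(C)$ is compact, then $P\setminus Z$ is nonempty and connected. The functor in Theorem C is fully faithful.*

*Proof.* Let $\Sigma\subset C$ be the compact set of all coordinates of points of $Z$. A closed disc minus $\Sigma$ is an increasing union of connected affinoids, obtained by removing finitely many small open discs. Products of connected rigid spaces over $C$ are connected. So the sets $O_j=\{t\in P:t_j\notin\Sigma\}$ and all their intersections are nonempty and connected.

Their union $P\setminus\Sigma^{\dim P}$ is therefore connected. Each remaining point of $P\setminus Z$ is classical, and has a polydisc neighbourhood in $P\setminus Z$ which meets this union. Thus $P\setminus Z$ is connected.

Two covers of $X$ are both trivial on a small polydisc $P$ around a given $z\in Z$. A morphism between them over $P\setminus Z$ therefore extends to $P$. Extensions are unique because $Z$ has empty interior, so they glue. ∎

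**Lemma 2.2.** *Let $Z\subset\mathbb B^{d}(C)$ be compact and disjoint from $\mathbb B^{d-1}\times\mathbb S$, where $\mathbb S=\{|y|=1\}$. Let $Y$ be a cover of $\mathbb B^d\setminus Z$. There is $\rho>0$ with the following property. For every open $T\subset\mathbb B^{d-1}$ with $(T\times\mathbb B)\cap Z=\emptyset$, the cover $Y|_{T\times\mathbb B(\rho)}$ is isomorphic to the pullback of $Y|_{T\times\{0\}}$.*

*Proof.* For $\rho<1$ consider the two maps
$$\mathbb B^{d-1}\times\mathbb S\times\mathbb B(\rho)\to\mathbb B^{d-1}\times\mathbb S,\qquad (x,y,\eta)\mapsto(x,y),\quad (x,y,\eta)\mapsto(x,y+\eta).$$
The two pullbacks of $Y$ agree along $\eta=0$. For an affinoid algebra $R$, the ring $\varinjlim_{\rho\to0}R\langle\eta/\rho\rangle$ is henselian along $(\eta)$. So this identification extends to an isomorphism for some $\rho$. Fix such a $\rho$. It does not depend on $T$.

First let $T$ be affinoid. Put $A=\mathcal O(Y|_{T\times\mathbb B})$ and $A'=\mathcal O(Y|_{T\times\mathbb S})$. By étaleness, the substitution $y\mapsto y+\eta$ extends uniquely to ring homomorphisms
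$$\tau:A\to A[[\eta]],\qquad\tau':A'\to A'[[\eta]]$$
which are the identity modulo $\eta$. They are compatible. By uniqueness and the choice of $\rho$, we have $\tau'(A')\subset A'\langle\eta/\rho\rangle$.

The map $A\to A'$ is an isometry for the spectral norms. Indeed, if $f\in A$ has characteristic polynomial $\xi^e+a_1\xi^{e-1}+\dots+a_e$ over $\mathcal O(T)\langle y\rangle$, then $\|f\|=\max_j\|a_j\|^{1/j}$. The same formula holds in $A'$, and $\mathcal O(T)\langle y\rangle\to\mathcal O(T)\langle y^{\pm1}\rangle$ is an isometry. Both $A$ and $A'$ are reduced, so their spectral norms define their topologies. Hence
$$\tau(A)\subset A\langle\eta/\rho\rangle.$$

Setting $y=0$ gives a homomorphism $A\to(A/yA)\langle\eta/\rho\rangle$ lying over $y\mapsto\eta$. This is a morphism of covers
$$Y|_{T\times\{0\}}\times\mathbb B(\rho)\to Y|_{T\times\mathbb B(\rho)}.$$
It is the identity over $T\times\{0\}$, hence an isomorphism. These isomorphisms are compatible with shrinking $T$, so they glue for general $T$. ∎

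*Proof of Theorem C.* By full faithfulness, local extensions glue. So it suffices to show that a cover $Y$ of $X\setminus Z$ is trivial on $P\setminus Z$ for some polydisc $P$ around a given $z\in Z$.

We may assume $X=\mathbb B^d$ and $z=0$. The norms of the points of $Z$ accumulate only at $0$. After shrinking and rescaling, we may therefore assume that they are all less than $1$. Choose $\rho$ satisfying Lemma 2.2 in all $d$ coordinate directions. With $\Sigma$ as in Lemma 2.1, put
$$P=\mathbb B(\rho)^d,\qquad D=\mathbb B(\rho)\setminus\Sigma,\qquad O_j=\{t\in P:t_j\in D\}.$$

For $i\ne j$, Lemma 2.2 shows that $Y|_{O_j}$ is isomorphic to its pullback under the retraction $t_i\mapsto0$. Composing these retractions, we see that $Y|_{O_j}$ is the pullback of a cover $Y_j$ of $D$ along $t_j$.

Since $d\ge2$, we can choose $i\ne j$. Choose also $c\in D(C)$. The disc
$$L=\{t\in P: t_i=c,\ t_l=0\text{ for }l\ne i,j\}$$
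lies in a fibre of $t_i:O_i\to D$, so $Y|_L$ is trivial. But $t_j:L\cap O_j\to D$ is an isomorphism, so $Y_j$ is trivial.

Thus $Y$ is trivial on each $O_j$. Normalize the trivializations at a common classical point. They glue, because the intersections $O_i\cap O_j$ are connected. So $Y$ is trivial on $P\setminus\Sigma^d$. By full faithfulness, applied to the space $P\setminus Z$, it is trivial on $P\setminus Z$. ∎

## 3. Presentations of Banach–Colmez spaces

From now on $C$ is the completed algebraic closure of $k((u))$, and $\mathfrak m\subset\mathcal O_C$ is the maximal ideal. Thus $\mathcal O_C/\mathfrak m=k$. A subscript $C$ denotes the product with $\operatorname{Spa}C$ over $k$. We use the following results of [FS].

* **(F1)** $U$ is a spatial diamond. In particular it is quasicompact and quasiseparated (Prop. II.3.7).
* **(F2)** As v-sheaves, $H^0(\mathcal O)=\underline E$ and $H^1(\mathcal O)=0$. Bundles with negative slopes have no sections. If $0<\lambda_i\le n$, then $H^0(\mathcal O(\lambda_i))\cong\operatorname{Spd}k[[t_1^{1/p^\infty},\dots,t_{d_i}^{1/p^\infty}]]$, with zero corresponding to the origin (Prop. II.2.5).
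* **(F3)** For $E=\mathbb Q_p$, the sheaf $H^0(\mathcal O(1))$ is the multiplicative group $1+\mathcal O^{\circ\circ}$. An element $w\in\mathbb Q_p$ acts by $z\mapsto z^w$ (Prop. II.2.2).
* **(F4)** On the curve attached to $C$, every bundle $\mathcal F$ with nonnegative slopes has a resolution $0\to\mathcal O(-1)^a\to\mathcal O^b\to\mathcal F\to0$ (Prop. II.3.1).

In cases (a), (b) and (c), let $X=(1+\mathcal O^{\circ\circ})^d_C$, with coordinates $z_i=1+t_i$, and put $r_\infty=1$. In case (d), let $X=\mathbb G_{a,C}^d$, with coordinates $t_i$, and put $r_\infty=\infty$. In each case $X$ is the diamond of the rigid open polydisc of radius $r_\infty$ over $C$, and it has the same étale site as that polydisc [S, Lemma 15.6].

In the multiplicative cases, write $z^w=\prod z_i^{w_i}$ for $w\in\mathbb Q_p^d$.

**Lemma 3.1.** *There is an isomorphism of pointed diamonds $B_C\cong X/\underline V$, for a subgroup $V\subset X(C)$. In case (d), $V\cong E^h$. In the other cases $V\cong\mathbb Q_p^a$. Put*
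$$V^\perp=\{w\in\mathbb Q_p^d: v^w=1\text{ for all }v\in V\}.$$
*Then $d+a=m+1$ and $V^\perp=0$ in cases (a) and (c), while $d+a=m$ and $V^\perp\ne0$ in case (b).*

*Proof.* If $n<\infty$, push $\mathcal E$ forward to the curve for $\mathbb Q_p$. This preserves $B$ and the degree, and divides the slopes by $n$. In case (b), including when $n=\infty$, use (F2) to replace each summand with $\lambda_i\le n$ by the bundle $\mathcal O(1)^{d_i}$ for $\mathbb Q_p$. This preserves the pointed sheaf $B$. Call the resulting bundle $\mathcal E'$.

In cases (a) and (b), $\mathcal E'$ has slopes at least $1$, degree $d$, and rank $\sum\min(d_i,nh_i)$. Applying (F4) to $\mathcal E'(-1)$ gives
$$0\to\mathcal O^a\to\mathcal O(1)^d\to\mathcal E'\to0,\qquad a=\sum\max(0,d_i-nh_i).$$
In case (c), applying (F4) to $\mathcal E'^\vee$ and dualizing gives
$$0\to\mathcal E'\to\mathcal O^a\to\mathcal O(1)^d\to0,\qquad a=d+nh.$$
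In both situations, taking cohomology gives $B_C=X/\underline{\mathbb Q_p^a}$.

The space $V^\perp$ consists of the maps $\mathcal O(1)^d\to\mathcal O(1)$ that kill the image of $\mathcal O^a$. It is zero in case (c). In cases (a) and (b) it equals $\operatorname{Hom}(\mathcal E',\mathcal O(1))$, which is nonzero exactly in case (b).

In case (d), $\mathcal E^\vee$ is globally generated by (F4). So there is an injection $\mathcal E\to\mathcal O^h$ with torsion cokernel of length $d$. In equal characteristic the curve is a quotient of the punctured disc with coordinate $\pi$. The cokernel is therefore a sum of sheaves $\mathcal O/(\pi-c)^j$ with $0\ne c\in\mathfrak m$, and its sheaf of sections is $\mathbb G_a^d$. Taking cohomology gives $B_C=\mathbb G_a^d/\underline{E^h}$. ∎

For $r\in|C^\times|$ with $r<r_\infty$, put
$$X_r=\{|t_i|\le r\ \forall i\},\qquad Z_r=X\setminus\bigcup_i\{|t_i|\ge r\},\qquad V_r=V\cap X_r,\qquad N_r=X_r/\underline{V_r}.$$
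Here $X_r$ is an affinoid perfectoid open subgroup. The set $Z_r$ is closed and quasicompact, and $X_s\subset Z_r\subset X_r$ for $s<r$.

The groups $V_r$ are compact open and form a basis of neighbourhoods of $0$ in $V$. To see this, note that $\|v\|=\max|t_i(v)|$ is continuous on $V$ and nonzero away from $0$. It is therefore bounded away from $0$ on a unit sphere of $V$. In the multiplicative cases $\|v^p\|=\|v\|^p$. In case (d), $\pi$ acts on $C^d$ by a topologically nilpotent linear operator. In either case $\|v\|\to r_\infty$ as $v\to\infty$ in $V$, which proves the claim.

It follows that the $N_r$ are quasicompact opens which exhaust $B_C$ and have intersection $\{0\}$. The image $\bar Z_r$ of $Z_r$ in $B_C$ is closed, because its preimage is a locally finite union of translates of $Z_r$. Hence:

**(3.2)** Every quasicompact subset of $B_C$ lies in some $\bar Z_r$. Every quasicompact subset of $U_C$ lies in some $\bar Z_r\setminus N_s$. All these sets are closed and quasicompact.

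## 4. Reduction to cohomology with compact support

Cohomology means v-cohomology. For étale sheaves it agrees with étale cohomology and commutes with cofiltered limits of spatial diamonds [S, Props. 14.7–14.9]. Put
$$R\Gamma_Z(Y,\mathcal F)=\operatorname{fib}\big(R\Gamma(Y,\mathcal F)\to R\Gamma(Y\setminus Z,\mathcal F)\big),\qquad R\Gamma_c(Y,\mathcal F)=\varinjlim_ZR\Gamma_Z(Y,\mathcal F),$$
where $Z$ runs over the closed quasicompact subsets of $Y$.

At the prime $p$ we use the v-sheaf
$$\mathcal Q=\mathcal O/\mathcal O^{\circ\circ}.$$
Let $T=\operatorname{Spa}(A,A^+)$ be affinoid perfectoid with pseudo-uniformizer $\varpi$. The higher cohomology of $\mathcal O$ on $T$ vanishes, and that of $\mathcal O^+$ is almost zero [S, Prop. 8.8]. So $\mathcal O^{\circ\circ}=\varinjlim\varpi^{1/p^j}\mathcal O^+$ has no higher cohomology on $T$, and
$$R\Gamma(T,\mathcal Q)=A/A^{\circ\circ}.$$
Let $F$ be the $p$-th power map. Since $F-1$ is bijective on $\mathcal O^{\circ\circ}$, the Artin–Schreier sequence gives an exact sequence
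$$0\to\mathbb F_p\to\mathcal Q\xrightarrow{F-1}\mathcal Q\to0.\tag{AS}$$

**Proposition 4.1.**

*(i) There are $\mathcal O_C$-linear, $F$-equivariant isomorphisms*
$$H^j(U,\mathcal Q)\otimes_kC/\mathfrak m\cong H_c^{j+1}(U_C,\mathcal Q).$$

*(ii) If $\ell\ne p$ and $\mathbb L$ is an $\mathbb F_\ell$-local system on $U$, then $H^j(U,\mathbb L)\cong H_c^{j+1}(U_C,\mathbb L)$.*

*Proof.* We first compute on a strictly totally disconnected $T=\operatorname{Spa}(A,A^+)$ over $U$. For rational numbers $0<\alpha\le\beta$, let
$$T_C[\alpha,\beta]=\{|\varpi|^\beta\le|u|\le|\varpi|^\alpha\}\subset T_C.$$
This is affinoid perfectoid. For $\alpha<\beta$, let $Z_{\alpha,\beta}$ be the complement of the two disjoint opens $\{|u|\ge|\varpi|^\alpha\}$ and $\{|u|\le|\varpi|^\beta\}$. We call these opens the two *ends*. The sets $Z_{\alpha,\beta}$ are cofinal among closed quasicompact subsets. By excision,
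$$R\Gamma_{Z_{\alpha,\beta}}=\operatorname{fib}\big(R\Gamma(T_C[\alpha,\beta])\to R\Gamma(T_C[\alpha,\alpha])\oplus R\Gamma(T_C[\beta,\beta])\big).\tag{$*$}$$

Let $\theta\in H^1_c(T_C,\mathbb Z)$ be the boundary of the function equal to $1$ on the first end and $0$ on the second. It is independent of $\varpi$ and natural in $T$. We claim that $H^j_c(T_C,\mathcal Q)$ and $H^j_c(T_C,\mathbb L)$ vanish for $j\ne1$, and that the following maps are isomorphisms:
$$\mathcal Q(T)\otimes_kC/\mathfrak m\to H_c^1(T_C,\mathcal Q),\quad f\otimes c\mapsto fc\,\theta;\qquad\quad\mathbb L(T)\to H^1_c(T_C,\mathbb L),\quad x\mapsto x\,\theta.$$
The first map is well defined: if $f\in A^{\circ\circ}$ or $c\in\mathfrak m$, then $fc$ is topologically nilpotent far enough into one of the ends. It is $\mathcal O_C$-linear and commutes with $F$.

The field $C$ is the completed union of the completed perfections $K=k((\sigma^{1/p^\infty}))$ of the finite extensions of $k((u))$. We have $T_C[\alpha,\beta]=\varprojlim_K T_K[\alpha,\beta]$, and each $T_K[\alpha,\beta]$ is a perfected closed annulus over $T$ with coordinate $\sigma$.

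*The claim for $\mathbb L$.* The cohomology of this annulus is $\mathbb L(T)$ in degree $0$, and $\mathbb L(T)$ times the Kummer class of $\sigma$ in degree $1$. The Kummer class dies when $K$ grows. So $R\Gamma(T_C[\alpha,\beta],\mathbb L)=\mathbb L(T)$, and $(*)$ gives the claim.

*The claim for $\mathcal Q$.* We have $\mathcal Q(T_C[\alpha,\beta])=\varinjlim_K\mathcal Q(T_K[\alpha,\beta])$, so we may replace $C$ by $K$. Let $v$ be the spectral valuation of $A$, normalized so that $\varpi$ has valuation $1$ at every rank one point. Write $|u|=|\sigma|^e$, and put
$$A_{i,\rho}=\{f\in A:v(f)+\rho i/e>0\}\qquad(i\in\mathbb Z[1/p]).$$
The spectral norm on an annulus is the maximum of the two boundary Gauss norms. Therefore
$$\mathcal Q(T_K[\alpha,\beta])=\bigoplus_i A/(A_{i,\alpha}\cap A_{i,\beta})\cdot\sigma^i.$$
So the map in $(*)$ is injective, with cokernel $\bigoplus_iA/(A_{i,\alpha}+A_{i,\beta})\cdot\sigma^i\theta$. Now $\bigcup_{\rho>0}A_{i,\rho}$ equals $A$ for $i>0$ and $A^{\circ\circ}$ for $i\le0$. The colimit of the cokernels is thus
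$$\bigoplus_{i\le0}A/A^{\circ\circ}\cdot\sigma^i\theta=\big(\mathcal Q(T)\otimes_kK/K^{\circ\circ}\big)\theta,$$
as claimed.

*Descent.* By (F1), $U$ has a v-hypercover $T_\bullet$ by strictly totally disconnected spaces, and each map $T_i\to U$ is quasicompact. By (3.2), the preimages of the closed quasicompact subsets of $U_C$ are cofinal among those of $T_{i,C}$. Take the filtered colimit of the descent spectral sequences with supports. We get a first quadrant spectral sequence
$$E_1^{i,j}=H^j_c(T_{i,C},\mathcal F)\Rightarrow H_c^{i+j}(U_C,\mathcal F).$$
Only the row $j=1$ is nonzero. That row is $\mathcal Q(T_\bullet)\otimes_kC/\mathfrak m$ for $\mathcal F=\mathcal Q$, and $\mathbb L(T_\bullet)$ for $\mathcal F=\mathbb L$. The complexes $\mathcal Q(T_\bullet)$ and $\mathbb L(T_\bullet)$ compute the cohomology of $U$. ∎

**Lemma 4.2.** *Let $\mathcal F$ be $\mathcal Q$ or an $\mathbb F_\ell$-local system on $B_C$. Let $\mathcal F_0$ be its value at the origin, so that $\mathcal Q_0=C/\mathfrak m$. There is a distinguished triangle*
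$$R\Gamma_c(U_C,\mathcal F)\to R\Gamma_c(B_C,\mathcal F)\to\mathcal F_0.$$

*Proof.* For $s<r$ we have a triangle $R\Gamma_{\bar Z_r\setminus N_s}\to R\Gamma_{\bar Z_r}\to R\Gamma(N_s)$. By (3.2), it suffices to show that $\varinjlim_{s\to0}R\Gamma(N_s,\mathcal F)=\mathcal F_0$.

For local systems this holds because $\varprojlim N_s=\operatorname{Spa}C$. For $\mathcal Q$, the Cartan–Leray spectral sequence identifies $R\Gamma(N_s,\mathcal Q)$ with the continuous cohomology of $V_s$ acting on the discrete module $\mathcal Q(X_s)$. The profinite groups $V_s$ shrink to $0$, so the colimit is $\varinjlim\mathcal Q(X_s)=C/\mathfrak m$. ∎

For a discrete $V$-module $M$, define
$$\mathbf H^i(M)=\varinjlim_{V'}H^i(V',M).$$
Here $V'$ runs over the compact open subgroups of $V$, ordered by inclusion, and the transition maps are corestrictions. This is a $\delta$-functor which commutes with filtered colimits.

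**Lemma 4.3.** *Let $\mathcal F$ be $\mathcal Q$ or $\mathbb F_\ell$. Suppose that $H_c^*(X,\mathcal F)$ is concentrated in one degree $b$. Then*
$$H_c^{b+i}(B_C,\mathcal F)=\mathbf H^i\big(H_c^b(X,\mathcal F)\big).$$

*Proof.* Let $V'\subset V$ be compact open. For $r$ close to $r_\infty$, the set $Z_r$ is $V'$-stable. By excision, cohomology with supports in $Z_r$ is computed on the quasicompact spaces $X_r$ and $X_r\setminus Z_r$. So for a profinite set $P$, the group $H^*_{Z_r\times P}(X\times\underline P,\mathcal F)$ consists of the locally constant maps $P\to H^*_{Z_r}(X,\mathcal F)$. The Cartan–Leray spectral sequence, followed by the colimit over $r$, gives
$$H_c^{b+i}(X/\underline{V'},\mathcal F)=H^i\big(V',H^b_c(X,\mathcal F)\big).$$
For $V'\subset V''$, the trace along the finite étale map $X/\underline{V'}\to X/\underline{V''}$ corresponds to corestriction. Indeed, both are induced by the augmentation $\mathbb Z[V''/V']\to\mathbb Z$.

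Let $Z_r'$ be the image of $Z_r$ in $X/\underline{V'}$. If $V'\supset V_r$, then $N_r$ is open in both $X/\underline{V'}$ and $B_C$. Excision then gives
$$H^*_{Z'_r}(X/\underline{V'},\mathcal F)=H^*_{\bar Z_r}(N_r,\mathcal F)=H^*_{\bar Z_r}(B_C,\mathcal F).$$
These identifications are compatible with increasing $r$. They are also compatible with traces, since $X/\underline{V'}\to X/\underline{V''}$ restricts to the identity of $N_r$. The pairs $(r,V')$ with $V'\supset V_r$ are cofinal among all pairs. Taking the colimit proves the lemma. ∎

## 5. A Fourier computation

Write $\mathcal C(P,M)$ for the locally constant, compactly supported functions $P\to M$.

**Lemma 5.1.** *In case (d), $R\Gamma_c(X,\mathcal Q)=0$. In the other cases $H_c^*(X,\mathcal Q)$ is concentrated in degree $d$, and there is an $\mathcal O_C$-linear isomorphism*
$$\Phi:\mathcal C(\mathbb Q_p^d,C/\mathfrak m)\xrightarrow{\sim}H_c^d(X,\mathcal Q).$$
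*Under $\Phi$, Frobenius acts by $(F\phi)(w)=\phi(w/p)^p$. Translation by $\epsilon\in X(C)$ acts as multiplication by the function $w\mapsto\epsilon^w$.*

*Proof.* By excision, $R\Gamma_{Z_r}(X,\mathcal Q)$ is computed by the augmented Čech complex whose terms, for $I\subset\{1,\dots,d\}$, are
$$\mathcal Q\Big(X_r\cap\bigcap_{i\in I}\{|t_i|=r\}\Big)=\bigoplus_\nu\ C/\{c:|c|\,r^{\nu_1+\dots+\nu_d}<1\}\cdot t^\nu.$$
Here $\nu\in\mathbb Z[1/p]^d$ satisfies $\nu_i\ge0$ for $i\notin I$. The $\nu$-part of the complex is exact unless all $\nu_i<0$. In that case it has a single term, in degree $d$.

A function $f$ on $\Omega_r=\bigcap_i\{|t_i|\ge r\}\subset X$ defines a Čech class $[f]\in H^d_{Z_r}(X,\mathcal Q)$, compatibly with increasing $r$. The class is zero if $f$ is topologically nilpotent, or if $f$ extends to one of the $(d-1)$-fold intersections. Let $r\to r_\infty$. If $r_\infty=\infty$, the colimit is zero. If $r_\infty=1$, we get
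$$H_c^d(X,\mathcal Q)=\bigoplus_{\nu_1,\dots,\nu_d<0}(C/\mathfrak m)\,t^\nu.$$

For $c\in C$ define
$$\Phi\big(c\cdot1_{w+p^j\mathbb Z_p^d}\big)=\left[\frac{c\,z^w}{\prod_i(1-z_i^{p^j})}\right].$$
Note that $1-z_i^{p^j}=-t_i^{p^j}$. This is well defined for three reasons.

* The class depends only on the coset of $w$, since $t_i^{p^j}$ divides $z_i^{p^jb}-1$ for $b\in\mathbb Z_p$.
* It vanishes for $c\in\mathfrak m$, as one sees by taking $r$ close to $1$.
* It is additive under subdivision of cosets, since $\sum_{b=0}^{p-1}z_i^{bp^j}/(1-z_i^{p^{j+1}})=1/(1-z_i^{p^j})$.

Fix $j\ge0$, and let $w$ run over $(p^{-j}\mathbb Z\cap[0,p^j))^d$. The families $(z^w)$ and $(t^w)$ are bases of the same $\mathbb F_p$-vector space. So $\Phi$ maps the functions on $p^{-j}\mathbb Z_p^d/p^j\mathbb Z_p^d$ isomorphically onto the sum of the $(C/\mathfrak m)t^\nu$ with all $\nu_i\in p^{-j}\mathbb Z\cap[-p^j,0)$. Hence $\Phi$ is bijective. The formula for $F$ is immediate from the definition.

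It remains to compute translations. Let $\delta=\max|\epsilon_i-1|$, and choose $r<1$ with $r^{d+1}>\delta$. Translation by $\epsilon$ preserves each open $\{|t_i|\ge r\}$, so it acts on Čech classes by the substitution $z\mapsto\epsilon z$. On $\Omega_r$ we have
$$\left|\frac{c\,\epsilon^wz^w}{\prod_i(1-\epsilon_iz_i)^{p^j}}-\frac{c\,\epsilon^wz^w}{\prod_i(1-z_i)^{p^j}}\right|\le|c|\,\big(\delta/r^{d+1}\big)^{p^j}.$$
For fixed $c$ and large $j$, this bound is less than $1$, uniformly in $w$. For such $j$, the function $w'\mapsto c\,\epsilon^{w'}$ is also constant modulo $\mathfrak m$ on each coset of $p^j\mathbb Z_p^d$. Subdividing into such cosets proves the formula. ∎

**Proposition 5.2.** *In case (d), $R\Gamma_c(B_C,\mathcal Q)=0$. In the other cases $H^*_c(B_C,\mathcal Q)$ is concentrated in degree $d+a$, and*
$$H_c^{d+a}(B_C,\mathcal Q)\cong\mathcal C(V^\perp,C/\mathfrak m),\qquad(F\phi)(w)=\phi(w/p)^p.$$

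*Proof.* Apply Lemmas 4.3 and 5.1. Case (d) follows at once. In the other cases we must compute $\mathbf H^*$ of the middle term of the $F$-equivariant exact sequence
$$0\to\mathcal C(\mathbb Q_p^d\setminus V^\perp,C/\mathfrak m)\to\mathcal C(\mathbb Q_p^d,C/\mathfrak m)\to\mathcal C(V^\perp,C/\mathfrak m)\to0.$$

*The first term contributes nothing.* Partition $\mathbb Q_p^d\setminus V^\perp$ into compact opens $P$, each admitting some $v\in V$ for which $|v^w-1|$ is a constant $\delta>0$ on $P$. It suffices to treat $M=\mathcal C(P,C/\mathfrak m)$.

Let $v_j=v^{1/p^j}\in V$. Then $|v_j^w-1|=\delta^{1/p^j}$ on $P$. So the operator $v_j-1$ on $M$ is a $V$-equivariant automorphism times a scalar $c_j$, with $|c_j|=\delta^{1/p^j}$. Since $V$ is abelian, $v_j-1$ induces zero on $H^i(V',M)$ whenever $v_j\in V'$. Hence every $c_j$ kills $\mathbf H^i(M)$. As $|c_j|\to1$, the ideal $\mathfrak m$ kills $\mathbf H^i(M)$.

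On the other hand, $M=\mathfrak m\otimes_{\mathcal O_C}M$, and $\mathfrak m$ is a filtered colimit of free modules. So $\mathbf H^i(M)=\mathfrak m\otimes_{\mathcal O_C}\mathbf H^i(M)$. This is zero because $\mathfrak m=\mathfrak m^2$.

*The last term.* The action of $V$ on it is trivial, so it suffices to compute $\mathbf H^i(\mathbb F_p)$. Write $V$ additively. For a lattice $V'\cong\mathbb Z_p^a$, we have $H^*(V',\mathbb F_p)=\bigwedge^*\operatorname{Hom}(V',\mathbb F_p)$. Restriction from $p^{-1}V'$ to $V'$ is bijective in degree $0$ and zero in positive degrees. By Poincaré duality, corestriction is bijective in degree $a$ and zero in the other degrees. So $\mathbf H^i(\mathbb F_p)$ is $\mathbb F_p$ for $i=a$, and zero otherwise. ∎

**Theorem 5.3.** *Let $d\ge2$. Then $U$ is connected, and its reduced cohomology is as follows.*

1. *For $\ell\ne p$, $\tilde H^*(U,\mathbb F_\ell)$ is one-dimensional and lies in degree $2d-1$.*
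2. *In cases (a) and (c), $\tilde H^*(U,\mathbb F_p)$ is one-dimensional and lies in degree $m$.*
3. *In case (b), $\tilde H^*(U,\mathbb F_p)$ has countably infinite dimension and lies in degree $m$.*
4. *In case (d), $\tilde H^*(U,\mathbb F_p)=0$.*

*Proof.* Let $\ell\ne p$. The compactly supported $\mathbb F_\ell$-cohomology of an open polydisc or of affine space is one-dimensional and lies in degree $2d$. Translations act trivially on it, by invariance of the trace map [Hu, Ch. 7]. The groups $V'$ are pro-$p$, so Lemma 4.3 gives $R\Gamma_c(B_C,\mathbb F_\ell)\cong\mathbb F_\ell[-2d]$. Lemma 4.2 and Proposition 4.1(ii) now give connectedness and (1).

The submodule of $C/\mathfrak m$ killed by $\mathfrak m$ is $k$. By Proposition 4.1(i), $H^j(U,\mathcal Q)$ is therefore the submodule of $H_c^{j+1}(U_C,\mathcal Q)$ killed by $\mathfrak m$, compatibly with $F$. Lemma 4.2 and Proposition 5.2 give
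$$H^0(U,\mathcal Q)=k,\qquad H^{d+a-1}(U,\mathcal Q)=\mathcal C(V^\perp,k),$$
and zero in all other degrees. In case (d) the second group is absent.

On $k$, the map $F-1$ is surjective with kernel $\mathbb F_p$. By (AS) and Lemma 3.1, this proves (2) and (4).

In case (b) we have $V^\perp\ne0$. The support of an $F$-fixed function on $V^\perp$ is compact, open and stable under $p^{\mathbb Z}$, hence empty. So $F-1$ is injective on $\mathcal C(V^\perp,k)$.

Choose a lattice $\Lambda\subset V^\perp$ and put $P=\Lambda\setminus p\Lambda$. Then
$$\mathcal C(V^\perp\setminus\{0\},k)=\bigoplus_{j\in\mathbb Z}F^j\,\mathcal C(P,k).$$
The cokernel of $F-1$ on this space is $\mathcal C(P,k)$, which has countably infinite dimension over $\mathbb F_p$. By the snake lemma for evaluation at $0$, the cokernel on $\mathcal C(V^\perp,k)$ is its quotient by a line. By (AS), this cokernel is $H^{d+a}(U,\mathbb F_p)$, and there is no other reduced cohomology. Since $d+a=m$, this proves (3). ∎

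## 6. Proof of Theorem A

### Simple connectivity

Let $f:Y\to U$ be a finite étale cover of degree $e$. Pull $Y_C$ back to $X\setminus V$. By Theorem C, applied over the characteristic $p$ field $C$, this pullback is trivial on $X_s\setminus V$ for small $s$.

The space $X_s\setminus V$ is connected by Lemma 2.1. So the descent datum to $N_s\setminus\{0\}$ is a continuous homomorphism $V_s\to\mathfrak S_e$. After shrinking $s$, this homomorphism is trivial. Thus $Y_C$ is trivial over $N_s\setminus\{0\}$, and it extends by gluing to a finite étale cover of $B_C$.

Choose $\ell\ne p$ and put $\mathbb L=f_*\mathbb F_\ell$. We have just extended its pullback to $U_C$ to a local system $\bar{\mathbb L}$ of rank $e$ on $B_C$.

The space $B_C$ is connected. It is not quasicompact: otherwise $B_C=N_r$ for some $r$, and the connected space $X$ would be a disjoint union of translates of $X_r$. So $H_c^0(B_C,\bar{\mathbb L})=0$. Lemma 4.2 and Proposition 4.1(ii) now give an injection
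$$\mathbb F_\ell^{\,e}=\bar{\mathbb L}_0\hookrightarrow H^1_c(U_C,\mathbb L)\cong H^0(U,\mathbb L)=H^0(Y,\mathbb F_\ell).$$
Hence $Y$ has at least $e$ connected components, so it is a trivial cover.

### The homotopy type

We use three standard facts from profinite homotopy theory; see [AM, §§3–4] and [L, App. E].

* A simply connected profinite space is a cofiltered limit of simply connected $\pi$-finite spaces. It is therefore the product of its pro-$\ell$ completions.
* The Hurewicz theorem holds for these spaces.
* A map of simply connected pro-$\ell$ spaces which is an isomorphism on $\mathbb F_\ell$-cohomology is an equivalence.

Let $\ell$ be any prime, possibly $p$, and let $P$ be the pro-$\ell$ completion of $\Pi(U)$. If $\tilde H^*(P,\mathbb F_\ell)=0$, then $P$ is contractible. Otherwise, by Theorem 5.3, this cohomology lies in a single degree $b\ge2$. It has a basis indexed by a set $I$, which is either a point or $\mathbb N$.

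The Bockstein sequence shows that $\tilde H^*(P,\mathbb Q_\ell/\mathbb Z_\ell)$ vanishes below degree $b$. In degree $b$ it is divisible, with $\ell$-torsion $\mathbb F_\ell^{(I)}$. By Pontryagin duality and the Hurewicz theorem, $P$ is $(b-1)$-connected and
$$\pi_b(P)=\prod_{i\in I}\mathbb Z_\ell\, e_i.$$

Write $P=\varprojlim P_\alpha$, where the $P_\alpha$ are pointed, simply connected, $\pi$-finite spaces with $\ell$-primary homotopy groups. The $\mathbb F_\ell$-cohomology of $P$ and of each $P_\alpha$ is countable. So some countable directed subsystem has the same cohomology as $P$. By the third fact above, we may assume that the system is a tower.

Let $S=S_\ell^b$ if $I$ is a point, and $S=W_\ell^b$ if $I=\mathbb N$. For each $\alpha$, almost all $e_i$ vanish in the finite group $\pi_b(P_\alpha)$. So the $e_i$ define compatible pointed homotopy classes $S\to P_\alpha$. Since the system is a tower, these lift to a map $S\to P$.

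This map is an isomorphism on $H^b(-,\mathbb F_\ell)=\operatorname{Hom}_{\rm cts}(\pi_b,\mathbb F_\ell)$, and neither space has other reduced cohomology. It is therefore an equivalence. Reading off $b$ and $I$ from Theorem 5.3 proves Theorem A. ∎

Corollary B is the case $\mathcal E=\mathcal O(d)$. There $m=\max(d,2d-n-1)<2d-1$, so the first nonzero homotopy group comes from the factor $\Pi_p$.
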